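\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title[Non-ergodic smooth maps conjugate to Anosov]{Non-ergodic smooth conservative diffeomorphisms conjugate to Anosov automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^\infty$ area-preserving diffeomorphisms of the 2-torus that are topologically conjugate to a hyperbolic automorphism and are not ergodic. Like the Katok map, they lie on the boundary of the set of Anosov diffeomorphisms. Area has exactly two ergodic components. One is Bernoulli with non-zero Lyapunov exponents. The other is a Cantor set with zero exponents, whose area can be arbitrarily close to one. We deduce that every closed orientable surface of positive genus carries a smooth expansive conservative diffeomorphism that is not ergodic, and that the frozen phase of the geometric potential can have an absolutely continuous equilibrium state.
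\end{abstract}

\maketitle

\section{Introduction}

The Katok map \cite{Kat} is obtained by slowing down a hyperbolic automorphism of $\T$ near its fixed point. It keeps three features of the automorphism: it is $C^\infty$, it preserves area, and it has the same topological dynamics. Uniform hyperbolicity is lost, but area is still Bernoulli and has non-zero Lyapunov exponents. The thermodynamic formalism of Pesin, Senti and Zhang \cite{PSZ} and of Wang \cite{Wan} builds on this. In \cite{Wan}, hyperbolicity of area gives the pressure gap for the geometric $t$-potentials with $t<1$. At $t=1$ there is a phase transition, after which the pressure is carried by a single neutral fixed point.

It is natural to ask how much of this picture is forced by the three features. Topological conjugacy gives expansivity, specification and a unique measure of maximal entropy. For a $C^2$ Anosov diffeomorphism, an invariant area is ergodic \cite{Ano}. It is also ergodic for Lewowicz's analytic example \cite{Lew80} and the related maps on the boundary of the Anosov set in \cite{CE}, and for the smooth and analytic models of pseudo-Anosov maps in \cite{GK,LL}; see the survey \cite{Pot}. So one is led to the following question. \emph{If a smooth area-preserving diffeomorphism of $\T$ is topologically conjugate to an Anosov diffeomorphism, must it be ergodic?} By the classification of Lewowicz and Hiraide \cite{Lew89,Hir}, this is the same as asking whether expansivity implies ergodicity on $\T$.

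In this paper we show that the answer is no, even in class $C^\infty$. We write $m$ for normalized area, $m_E$ for its normalized restriction to a set $E$, and $\chi^+$ for the larger Lyapunov exponent.

\begin{theorem}\label{main}
Let $A\in SL(2,\Z)$ have trace greater than $2$, and let $\varepsilon>0$. There are a $C^\infty$ area-preserving diffeomorphism $f$ of $\T$ and an $f$-invariant Cantor set $K$ with the following properties.
\begin{enumerate}
\item $f$ is topologically conjugate to $A$, and it is the $C^\infty$ limit of a path of area-preserving Anosov diffeomorphisms.
\item $1-\varepsilon<m(K)<1$. The measure $m_K$ is ergodic, has zero Lyapunov exponents, and is a tower over the dyadic odometer.
\item On the open dense set $\T\setminus K$, area is Bernoulli and has non-zero Lyapunov exponents.
\end{enumerate}
\end{theorem}

The sphere has no expansive homeomorphism \cite{Lew89,Hir}. The phenomenon occurs on all the other orientable surfaces.

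\begin{theorem}\label{genus}
For every $\varepsilon>0$, every closed orientable surface of positive genus carries an expansive $C^\infty$ area-preserving diffeomorphism with an invariant Cantor set of area greater than $1-\varepsilon$, on which the Lyapunov exponents vanish almost everywhere.
\end{theorem}

Let $\mathscr P(t)=\sup_\mu\{h_\mu(f)-t\int\chi^+d\mu\}$, the supremum being over invariant probability measures, and call a maximizing measure an equilibrium state at $t$. For the Katok map this is the pressure function of \cite{PSZ,Wan}.

\begin{corollary}\label{thermo}
For the map of Theorem \ref{main}, $\mathscr P(t)>0$ for $t<1$ and $\mathscr P(t)=0$ for $t\ge1$. The absolutely continuous measure $m_K$ is an equilibrium state at every $t\ge1$. At $t=1$ there are two absolutely continuous ergodic equilibrium states. The zero level set of the Lyapunov spectrum has area greater than $1-\varepsilon$.
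\end{corollary}

We build the examples among \emph{monotone} maps, whose derivatives have non-negative entries in linear coordinates where $A$ is a positive matrix. Within this class, Theorem \ref{main} cannot be improved to $m(K)=1$ or to analytic regularity.

\begin{proposition}\label{sharp}
Let $f$ be a monotone diffeomorphism of $\T$ that is homotopic and topologically conjugate to $A$ and preserves a smooth area form. Then this area has positive entropy. If $f$ is real-analytic, it is Bernoulli.
\end{proposition}

We do not know whether either conclusion holds without monotonicity.

Here is the idea of the construction. We create a heteroclinic cycle between two saddles, one of which stretches vertical segments while the other shrinks them. Between the two passages we apply a shear of size about $2^{-n}$ on an interval of length about $n^{-5}$. Such shears are summable in the $C^\infty$ topology. The second passage magnifies the shear into a cut that separates two halves of a rectangle, and only a proportion $n^{-2}$ of the area is lost. We arrange these cuts as a binary counter. They then separate any two points of a set of positive area, although the derivative keeps returning to the identity.

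We briefly compare our results with earlier work. Bowen's horseshoe of positive area \cite{Bow} is only $C^1$. In the essential coexistence examples of Hu, Pesin and Talitskaya \cite{HPT} and of Chen, Hu, Pesin and Zhang \cite{CHPZ}, a dense Bernoulli component coexists with a positive-volume set of zero exponents. That set consists of fixed points or of invariant tori carrying translations, which expansivity excludes. To our knowledge, Theorem \ref{main} gives the first such example that is expansive. Our use of monotonicity comes from Lewowicz's Lyapunov functions \cite{Lew80} and Wojtkowski's cones \cite{Woj}. Magnifying small shears by long passages near a saddle is an idea from \cite{GTS,BT}. The counter is in the spirit of Moore's generalized shifts \cite{Moo}, and we make $K$ large by a variant of Katok's slow-down.

The paper is organized as follows. In $\mathsection 2$ we give criteria for conjugacy and for hyperbolicity of monotone maps. In $\mathsection 3$ we construct local models. In $\mathsection 4$ we build the heteroclinic cycle, and in $\mathsection 5$ the Cantor set. Theorems \ref{main} and \ref{genus} are proved in $\mathsection 6$, and the remaining statements in $\mathsection 7$.

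\section{Main technique}

\subsection{Monotone maps}
If $e_1,e_2$ are the expanding and contracting eigenvectors of $A$, then $A$ has positive entries in the basis $e_1+e_2$, $e_1-e_2$. We use linear coordinates $(x,y)$ in this basis, so that $\T=\R^2/\Gamma$ for a lattice $\Gamma$. Rectangles and squares are closed and have sides parallel to the axes, unless stated otherwise.

\begin{definition}
An orientation-preserving $C^\infty$ diffeomorphism $f$ of $\T$ or $\R^2$ is \emph{monotone} if $Df$ has non-negative entries everywhere. It is \emph{strict} at $z$ if all entries of $Df(z)$ are positive. We write $Z(f)$ for the closed set where $f$ is not strict, and $N(f)=\bigcap_{n\in\Z}f^nZ(f)$.
\end{definition}

The diagonal entries of $Df$ are always positive, because $\det Df>0$. Hence a composition of monotone maps is monotone, and an off-diagonal entry of its derivative is positive as soon as this holds for one factor. These notions are unchanged when $x$ and $y$ are exchanged.

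\subsection{A criterion for conjugacy}

\begin{proposition}\label{conj}
Let $f$ be a monotone diffeomorphism of $\T$ that is homotopic to $A$ and preserves a smooth area form. If $N(f)$ contains no non-degenerate horizontal or vertical segment, then $f$ is topologically conjugate to $A$.
\end{proposition}

\begin{proof}
Let $F$ be a lift of $f$. By Franks \cite{Fra}, there is a continuous surjection $H:\R^2\to\R^2$ such that $H-\mathrm{id}$ is $\Gamma$-periodic and $HF=AH$. It suffices to show that $H$ is injective. Suppose that $z\ne z'$ and $H(z)=H(z')$. Then $|F^nz-F^nz'|$ is bounded over $n\in\Z$.

Write $z\le z'$ for the coordinatewise order, and $[z,z']$ for the rectangle with these two corners. The map $F$ preserves the order, so $F[z,z']\subset[Fz,Fz']$. It also preserves strict inequality in each coordinate.

Suppose first that, for some $n$, one of $F^nz,F^nz'$ is strictly below and to the left of the other. From that time on, the invariant area of the rectangle they span is non-decreasing and bounded. Let $c>0$ be its limit. Modulo $\Gamma$, the pairs $(F^nz,F^nz')$ accumulate as $n\to+\infty$ on a pair $(w,w')$. Every rectangle $[F^kw,F^kw']$, $k\in\Z$, has area $c$, so $F$ maps each of them \emph{onto} the next. It therefore maps sides to sides. We obtain a segment all of whose iterates are horizontal or vertical segments.

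If at some time one point is strictly above and to the left of the other, the same argument applies to $F^{-1}$, which is monotone after the reflection $y\mapsto-y$. In the remaining case, $F^nz$ and $F^nz'$ lie on a horizontal or vertical line for every $n$. The segments joining them are then order intervals, and $F$ maps each onto the next.

In all cases there is a segment whose iterates are all horizontal or vertical. The map is not strict at any point of these iterates, so the segment projects into $N(f)$. This is a contradiction.
\end{proof}

\subsection{Lyapunov exponents}
The first assertion below is a case of Wojtkowski's theorem \cite{Woj}.

\begin{proposition}\label{hyp}
Let $f$ be a monotone diffeomorphism of $\T$ preserving a smooth area form. Then $\chi^+>0$ almost everywhere outside $N(f)$. If $f$ is topologically conjugate to $A$ and $N(f)\neq\T$, then the restriction of area to $\T\setminus N(f)$ is Bernoulli.
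\end{proposition}

\begin{proof}
Write $Df=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $J=ad-bc$. For $v_1,v_2>0$,
\[
(av_1+bv_2)(cv_1+dv_2)\ge J\,(1+2bc/J)\,v_1v_2 .
\]
The Jacobians of the iterates of $f$ are bounded away from $0$ and $\infty$. So $2\chi^+$ is at least the Birkhoff average of $\log(1+2bc/J)$. This average is positive at almost every point whose orbit leaves $Z(f)$.

By Pesin theory \cite{Pes}, the normalized area of any invariant subset of $\T\setminus N(f)$ of positive measure is an SRB measure. A topologically transitive $C^{1+\alpha}$ surface diffeomorphism has at most one SRB measure \cite{RRTU}. Every iterate of $f$ is transitive, so area on $\T\setminus N(f)$ is ergodic for every iterate. A smooth hyperbolic measure with this property is Bernoulli \cite{Pes}.
\end{proof}

\section{Local models and their properties}

\subsection{Generating functions}
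A smooth function $W(X,y)$ with $W_{Xy}>0$ generates an area-preserving map $(x,y)\mapsto(X,Y)$ by $x=W_y$, $Y=W_X$. Its derivative is
\[
\frac1{W_{Xy}}\begin{pmatrix}1&-W_{yy}\\ W_{XX}&W_{Xy}^2-W_{XX}W_{yy}\end{pmatrix}.
\]
So the map is monotone exactly when $W_{XX}\ge0\ge W_{yy}$, and strict where both inequalities are strict. Every monotone map with Jacobian $1$ is locally of this form. If $W_{Xy}\ge1/2$ on the whole plane, we obtain a diffeomorphism of $\R^2$. If $W$ is changed inside a square and $W_{Xy}$ stays positive, the map is changed on a compact set and remains a diffeomorphism with the same image.

In $\mathsection\mathsection$3.1--3.2, $f$ is monotone with Jacobian $1$, and so are all its modifications.

\begin{lemma}\label{lin}
Let $f$ be strict at $z$, and let $M'$ be a positive matrix of determinant $1$. One can change $f$ in an arbitrarily small neighborhood of $z$, keeping it strict there, so that $f(z+u)=f(z)+M'u$ for small $u$.
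\end{lemma}

\begin{proof}
Center the coordinates at $z$ and $f(z)$. Let $W$ and $W'$ generate $f$ and $M'$, both vanishing to second order at $0$. Let $\zeta$ be a slowly varying function of $\log r$, where $r=|(X,y)|$, with values in $[0,1]$, equal to $1$ near $0$ and supported in a small ball. Then $r|D\zeta|+r^2|D^2\zeta|$ is uniformly small. Hence the Hessian of $W+\zeta(W'-W)$ on this ball is uniformly close to a convex combination of the Hessians of $W$ and $W'$ at $0$. The strict inequalities $W_{XX}>0$, $W_{Xy}>0$, $W_{yy}<0$ therefore persist.
\end{proof}

\subsection{Patches}

\begin{lemma}\label{model}
There is a monotone area-preserving diffeomorphism $G_1$ of $\R^2$ which equals a positive linear map $M_1$ outside a compact set, equals the identity on $[-1,1]^2$, and has $Z(G_1)=[-1,1]^2$. There is also such a map which is instead infinitely tangent to the identity at $0$ and strict elsewhere.
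\end{lemma}

\begin{proof}
Choose compactly supported smooth functions as follows.
\begin{itemize}
\item $\psi$ is supported in $[-3,3]$, equals $-t^2/2$ on $[-1,1]$, and has $\psi''>-1$ elsewhere.
\item $\zeta$ takes values in $[0,1]$, equals $1$ on $[-3,3]$, and has small first and second derivatives.
\item $\beta\ge0$, and $\beta''<0$ on $[-2,2]$.
\item $\phi\ge0$ vanishes on $[-1,1]$, is positive on the rest of $\operatorname{supp}\zeta$, and is convex on $[-2,2]$.
\end{itemize}
For small $\kappa>0$, put $E(X,y)=\psi(X)\zeta(y)+\kappa\phi(X)\beta(y)$ and
\[
W=Xy+\tfrac12(X^2-y^2)+E(X,y)-E(y,X).
\]
Then $W_{Xy}\ge1/2$, $W=Xy$ on $[-1,1]^2$, and
\[
W_{XX}=\big[1+\psi''(X)\zeta(y)-\psi(y)\zeta''(X)\big]+\kappa\big[\phi''(X)\beta(y)-\phi(y)\beta''(X)\big].
\]
The first bracket is non-negative. It vanishes only if $|X|\le1$ and $\zeta(y)=1$, and it is bounded away from $0$ for $|X|\ge2$. The second bracket is non-negative for $|X|\le2$, and positive if $|X|\le1$, $\zeta(y)=1$ and $|y|>1$. Thus $W_{XX}>0$ off the square. Since $W_{yy}(X,y)=-W_{XX}(y,X)$, the first statement follows. For the second, replace $[-1,1]$ by $\{0\}$ and let $\psi+t^2/2$ and $\phi$ vanish to infinite order at $0$.
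\end{proof}

Throughout the paper,
\[
\lambda=11/10,\qquad D=\operatorname{diag}(\lambda,\lambda^{-1}).
\]
Let $f$ be strict at $z$ and let $j\in\Z$. Apply Lemma \ref{lin} with $M'=D^jM_1$, and then replace $f(z+u)$ near $z$ by $f(z)+rD^jG_1(u/r)$ with $r$ small. This change has arbitrarily small support. It creates a square $P$ centered at $z$ on which $f(z+u)=f(z)+D^ju$, and the map is strict on the rest of the support. We call $P$ a \emph{patch} with linear part $D^j$.

\begin{lemma}\label{insert}
Let $P$ be a patch or a single strict point, and let $U\supset P$ be an open square such that $f$ is strict on $\overline U\setminus P$. Fix a cutoff $\zeta$ supported in $U$ and equal to $1$ near $P$. Let $E$ be smooth on $\overline U$, with $E_{XX}\ge0\ge E_{yy}$, and let $\Theta$ be generated by $Xy+\zeta E$. If $\|E\|_{C^2}$ is small, then $f\circ\Theta$ is monotone. It fails to be strict at $z\in U$ only if $\Theta(z)\in P\cap Z(f)$ and $\Theta$ is not strict at $z$.
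\end{lemma}

\begin{proof}
On a fixed neighborhood of $P$ the map $\Theta$ is monotone, and the claim follows from the rule for compositions. On the rest of $\overline U$, the entries of $Df\circ\Theta$ are bounded away from $0$ and $D\Theta$ is close to the identity.
\end{proof}

When $E$ is linear, $\Theta$ is a translation near $P$. We call this modification a \emph{shift}.

We will use the linear map
\[
M(x,y)=(X,Y),\qquad X=x+2y,\quad Y=y+2X .
\]
Where $f=M$, the above modifications can be rescaled. Thus there is a constant $\kappa_0$ such that a patch of side $d$ with identity linear part can be made inside a ball of radius $\kappa_0d$. Likewise, a shift by a vector of length $d$ can be made inside a ball of radius $\kappa_0d$.

\subsection{The slow-down}
Let $w_k=(x_k,y_k)=M^k(-\frac12,\frac12)$, so that $w_1=(\frac12,\frac32)$. All coordinates are half-integers, $y_{-k}=y_k$ and $x_{1-k}=-x_k$. For $k\ge1$ both $x_k$ and $y_k$ increase exponentially. Fix $0<\eta<1/10$, and let $S_k$ be the square with center $w_k$ and side $1-2\eta$.

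\begin{proposition}\label{slow}
There are an integer $k_0$ and a ball $B$ about $0$ such that, for every integer $Q\ge1$, there are a smooth density $\rho\ge1$ and a monotone diffeomorphism $G$ of $\R^2$ preserving $\rho\,dx\,dy$, with the following properties.
\begin{enumerate}
\item $G=M$ and $\rho=1$ outside $B$. The same holds on the balls of radius $\kappa_0$ about $w_k$, $|k|>k_0$, and these balls are pairwise disjoint.
\item An iterate of $G$ translates $S_{-k_0}$ onto $S_{k_0+1}$, and $2Q$ of the intermediate images are pairwise disjoint.
\item $N(G)\subset\{0\}$.
\item $x\rho_x\le0$, $y\rho_y\le0$, and $\int(\rho-1)\,dx\,dy\le2Q(1+2\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi$ be even and supported in $(-\frac12,\frac12)$, with $|\psi'|\le1$, $\psi''\ge-2$, and $\psi'(t)=-2t$ for $|t|\le(1-\eta)/2$. Put
\[
\psi_1(X)=\sum_{|k|\le k_0}\psi(X-x_{k+1}),\qquad \psi_2(y)=\sum_{k=0}^{k_0}\psi(y-y_k).
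\]
The functions $b(X)=2X+\psi_1'(X)$ and $a(y)=2y+\psi_2'(y)$ are non-decreasing. For $|k|\le k_0$, they equal $2x_{k+1}$ and $2y_k$ within distance $(1-\eta)/2$ of $x_{k+1}$ and $y_k$, respectively.

Let $\Lambda=1+16Q/\eta$. Modify $b$ inside $(-\eta/2,\eta/2)$, keeping it odd there, non-decreasing, and positive for $X>0$, so that it equals $b_0=\eta/(4Q)$ on $[\eta/\Lambda,Q/\Lambda]$. This changes $\psi_1$ only on that interval. The functions $\psi_1$ and $\psi_1'$ stay bounded independently of $Q$.

Take $L>10$ such that $(-L,L)$ contains the supports of $\psi_1$ and $\psi_2$. Let $\zeta$ be compactly supported, with values in $[0,1]$ and small first and second derivatives, and equal to $1$ exactly on $[-L,L]$. Let $G_0$ be generated by
\[
W=Xy+X^2-y^2+\psi_1(X)\zeta(y)-\psi_2(y)\zeta(X).
\]
We have $W_{XX}\ge1$ for $|X|>L$, and $W_{XX}=2(1-\zeta(y))+\zeta(y)b'(X)$ for $|X|\le L$. Similar formulas hold for $-W_{yy}$. So $G_0$ is monotone, and it is strict outside the compact set $\Omega=T_1^{-1}([-L,L]^2)$. On $\Omega$ it equals $T_2T_1$, where
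\[
T_1(x,y)=(x+a(y),y),\qquad T_2(X,y)=(X,y+b(X)).
\]
It translates $S_k$ onto $S_{k+1}$ for $|k|\le k_0$. If $k_0$ is large and $|k|>k_0$, then $x_{k+1}$ and $y_k$ are far from the supports of $\psi_1$ and $\psi_2$. Thus $G_0$ satisfies (1), with $B$ independent of $Q$.

Now put $\rho=1+(\Lambda-1)\beta_1(x)\beta_2(y)$. Here $\beta_1,\beta_2$ take values in $[0,1]$, are non-decreasing on $(-\infty,0]$, and are non-increasing on $[0,\infty)$. The function $\beta_1$ is even, is supported in $|x|\le\eta/8$, equals $1$ for $|x|\le Q/\Lambda$, and has integral $\eta/8$. The function $\beta_2$ equals $1$ on $[0,1]$ and is supported in $[-\eta,1+\eta]$. Then (4) holds. Define $T_1^\rho(x,y)=(X,y)$ and $T_2^\rho(X,y)=(X,Y)$ by
\[
\int_x^X\rho(t,y)\,dt=a(y),\qquad \int_y^Y\rho(X,t)\,dt=b(X).
\]
These diffeomorphisms preserve $\rho\,dx\,dy$. Since $X-x$ has the sign of $y$,
\[
\rho(X,y)\frac{\partial X}{\partial y}=a'(y)-\int_x^X\rho_y(t,y)\,dt\ge0 .
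\]
So $T_1^\rho$ is monotone, and so is $T_2^\rho$ by the same computation. The maps $T_2^\rho T_1^\rho$ and $T_2T_1$ agree outside $T_1^{-1}([-10,10]^2)$. Define $G=T_2^\rho T_1^\rho$ on $\Omega$ and $G=G_0$ elsewhere. This is a monotone diffeomorphism preserving $\rho\,dx\,dy$, and (1) holds for large $k_0$.

The product $xy$ is strictly increased by $T_2^\rho T_1^\rho$ except at the origin. So the only orbit contained in $\Omega$ is the origin, which gives (3).

The steps $S_k\to S_{k+1}$ with $k\ne0$ are not affected by $\rho$. To follow $S_0$, use the coordinate $\xi=\int_0^x\rho(t,\frac12)\,dt$. We have $\xi=\Lambda x$ for $|\xi|\le Q$, and $\xi=x\pm Q$ for $\pm x\ge\eta/8$. As long as $y\in[\eta/2,1-\eta/2]$, the map $T_1^\rho$ adds $1$ to $\xi$. The next $2Q$ images of $S_0$ therefore lie in distinct columns inside $\eta\le|\xi|\le Q$. There $T_2^\rho$ moves them down by $b_0/\Lambda$ a total of $Q$ times, and then up by the same amount $Q$ times. The vertical displacement never exceeds $\eta/4$, so the condition on $y$ is maintained. Hence $G^{2Q+1}$ translates $S_0$ onto $S_1$, and (2) follows.
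\end{proof}

\section{Construction of the cycle}

\subsection{The saddles}
Choose non-zero periodic points $p,q$ of $A$ with distinct orbits. Modify $A$ so that it equals $M$ near $0$ and has a patch at each point of these two orbits. The linear part is $D^{-1}$ at $p$, $D$ at $q$, and the identity at the other points. Call the resulting map $f_1$, and call these patches the \emph{saddle patches}.

We take the modifications so small that an orbit staying near these three periodic orbits must follow one of them. An orbit contained in the saddle patches is then the orbit of $p$ or $q$, because the return maps are $D^{-1}$ and $D$. By Proposition \ref{conj}, $f_1$ is topologically conjugate to $A$.

\subsection{The connections}
Write $w_0=w^u+w^s$, where $Mw^u=\mu w^u$, $Mw^s=\mu^{-1}w^s$ and $\mu>1$. For $A$, every unstable half-line meets every stable half-line. Using the conjugacy, we can choose four heteroclinic orbits of $f_1$, which we call \emph{connections}:
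\begin{itemize}
\item $\gamma_0$ goes from $p$ to $q$, with both tails on positive vertical half-axes.
\item $\gamma_1$ goes from $q$ to $p$, with both tails on positive horizontal half-axes.
\item $\gamma_-$ leaves $q$ along its positive horizontal half-axis and tends to $0$ along $\R_+w^s$.
\item $\gamma_+$ leaves $0$ along $\R_+w^u$ and tends to $p$ along its positive horizontal half-axis.
\end{itemize}
Each connection contains a strict point, and all points of the connections are isolated in the closure of their union.

\begin{lemma}
After finitely many shifts at strict points, we may assume the following. No point of a connection lies on the boundary of a patch. For some $\delta_0>0$, we have $z_-:=\delta_0w^s\in\gamma_-$ and $z_+:=\delta_0w^u\in\gamma_+$. The map $f_1$ equals $M$ near $0$, near the forward orbit of $z_-$, and near the backward orbit of $z_+$.
\end{lemma}

\begin{proof}
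On a connection starting at $p$ or $q$, the points up to the first strict point lie on half-axes. Slide this part of the orbit slightly toward the periodic orbit, so that its non-strict points become interior to the patches. Do the same for the part after the last strict point. At an end that tends to $0$, use any point close to $0$ as the first or last strict point, and do not slide. Replace the finite middle part by a nearby orbit segment that avoids the boundaries of the patches. The small jumps so created occur at strict points, and we close them by shifts.

Near $0$, the tails of $\gamma_-$ and $\gamma_+$ are $\{\mu^{-j}\delta_0w^s\}_{j\ge0}$ and $\{\mu^{-j}\delta_1w^u\}_{j\ge0}$. Replace the second tail by $\{\mu^{-j}\delta^{(j)}w^u\}$, where $\delta^{(0)}=\delta_1$, $\delta^{(j)}=\delta_0$ for large $j$, and consecutive ratios are close to $1$. Close the finitely many jumps by rescaled shifts in disjoint balls. Finally, divide $\delta_0$ by a large power of $\mu$.
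\end{proof}

\subsection{Passages}
Choose strict points $v_0\in\gamma_0$ and $v_1\in\gamma_1$. Choose small disjoint neighborhoods $O_0,O_1,O_-,O_+$ of $v_0,v_1,Mz_-,M^{-1}z_+$. Their closures should consist of strict points and contain no other point of the closure of the connections.

Omit the points of $\gamma_-$ after $z_-$ and the points of $\gamma_+$ before $z_+$. Only finitely many strict points of the connections remain, and we make a patch at each of them. We call these the \emph{connection patches}. Their linear parts are the identity, except at $v_0$ and $v_1$, where they are powers of $D$ specified below. Denote the new map by $f_2$. By taking the supports of these modifications small, we ensure the following.

\begin{itemize}
\item[($\ast$)] For every homeomorphism $C^0$-close to $f_2$, an orbit that comes close enough to a connection patch of $\gamma_i$ passes through $O_i$, for $i\in\{0,1,-,+\}$.
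\end{itemize}

We use coordinates $(s,t)$ centered at each of $v_0,v_1,z_-,z_+$. At $v_0$ we set $(s,t)=(y,x)$, and at the other three points $(s,t)=(x,y)$.

\begin{lemma}\label{passage}
There are $\sigma>0$ and positive constants $c_z,c'_z$ with the following property. Let $(z,z')$ be one of the pairs $(v_0,v_1)$, $(v_1,v_0)$, $(v_0,z_-)$, $(z_+,v_0)$, and let $\epsilon\in\lambda^{\Z}$ be sufficiently small. Then an iterate of $f_2$ maps
\begin{equation}\label{pass}
\big(s,\ \epsilon(s'+c_{z'})\big)\text{ near }z\quad\text{to}\quad\big(s',\ \epsilon(s+c'_z)\big)\text{ near }z'
\end{equation}
for all $|s|,|s'|\le\sigma$. In between, the orbit stays in patches other than those at $v_0,v_1,z_\pm$. The linear parts at $v_0,v_1$ can be chosen so that $c_{v_i}\ge10c'_{v_i}$ for $i=0,1$.
\end{lemma}

\begin{proof}
Near each point of the connections that we did not omit, $f_2$ is affine with linear part a power of $D$. Consider $(v_0,v_1)$; the other pairs are treated in the same way. Some iterate takes $(s,t)$ near $v_0$ to the point $(\nu^{-1}t,\nu(s+c'_{v_0}))$, written in the coordinates $(x,y)$ centered at $q$. Likewise, $(s',t')$ near $v_1$ is an iterate of $(\nu'(s'+c_{v_1}),t'/\nu')$. Here $\nu,\nu'\in\lambda^{\Z}$, and the constants are positive by the choice of half-axes. We may take $\nu,\nu'$ small, so that the return map near $q$ acts as $D$ between these two points. Applying $D^j$ gives \eqref{pass} with $\epsilon=\nu\nu'\lambda^{-j}$.

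The constant $c'_{v_i}$ is inversely proportional to the factor by which the patch at $v_i$ stretches $s$. The other constants do not depend on this factor, and no constant depends on the sizes of the patches. A large factor gives the last assertion.
\end{proof}

\section{Construction of the Cantor set}

The parameters are chosen in the following order: $\eta$, a large even integer $n_0$, a large integer $l$, and finally $Q$. How large $l$ must be does not depend on $Q$. Put
\[
\delta=\delta_0\mu^{-l},\qquad d=(1-2\eta)\delta .
\]
Then $\delta S_k$ has side $d$, and $\delta w_{\pm l}\to z_\pm$ as $l\to\infty$. We write $v_n=v_{n\bmod 2}$.

\subsection{The rectangles}
Choose $\tau\in\lambda^{\Z}$ so that $\ell_*=d/\tau$ lies in $[\frac12n_0^{-3},\frac\lambda2n_0^{-3})$. Note that $\tau\to0$ as $l\to\infty$. Put
\[
L_{n_0}=-1/n_0+[0,\ell_*],\qquad R_{n_0}=1/n_0+[0,\ell_*].
\]
For $n>n_0$, let $r_n=\frac12(1-n^{-2})$. Given $\ell_n>0$, define
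\[
J_n=1/n+[0,\ell_n],\qquad J_n'=J_n+(1-r_n)\ell_n .
\]
Let $L_n$ and $C_n$ be the left and right end intervals of $J_n$ of length $r_n\ell_n$. Then $C_n$ is also the left end interval of $J'_n$ of this length. Let $R_n$ be the right one. The numbers $\ell_n\in[n^{-3},\lambda n^{-3})$ and $\epsilon_n\in\lambda^{\Z}$ are determined inductively by
\begin{equation}\label{lengths}
\epsilon_{n_0+1}\ell_{n_0+1}=\tau d,\qquad \epsilon_{n+1}\ell_{n+1}=\epsilon_n|L_{n-1}|\quad(n>n_0).
\end{equation}
Since $\lambda=11/10$, for large $n_0$ we have
\begin{equation}\label{ratio}
\epsilon_{n_0+1}\le\tau^2,\qquad 0.4\le\epsilon_{n+1}/\epsilon_n\le0.6 .
\end{equation}
All these intervals lie in $[-\sigma,\sigma]$. We call $L_n,C_n,R_n$ the \emph{plateaus} at $v_n$. Those at $v_0$ are pairwise disjoint, and so are those at $v_1$.

In formulas with index $n$, we abbreviate $c=c_{v_{n+1}}$ and $c'=c'_{v_{n+1}}$. Let $I_+$ and $I_-$ be the intervals of length $\tau d$ centered at $\tau c'_{z_+}$ and $\tau c_{z_-}$. In the coordinates $(s,t)$ at $v_n$, define
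\begin{align*}
\cA_{n_0}&=L_{n_0}\times I_+,\\
\cA_n&=J_n\times\epsilon_n(c'+L_{n-1})&&(n>n_0),\\
\cB_n&=R_n\times\epsilon_{n+1}(c'+J'_{n+1})&&(n\ge n_0).
\end{align*}
For $n>n_0$, let $\cA_n^1$ and $\cA_n^0$ be the parts of $\cA_n$ over $L_n$ and $C_n$. Put $\cA^1_{n_0}=\cA_{n_0}$. Each plateau now has exactly one of the rectangles $\cA_n^1,\cA_n^0,\cB_n$ over it. For $i=0,1$, let $\cD_i$ be the union of these rectangles at $v_i$ and the point $v_i$. This is a compact subset of the interior of the patch at $v_i$.

By \eqref{lengths}, the following maps are translations in the $t$ direction:
\begin{equation}\label{table}
\begin{aligned}
\cA_n^1&\to L_n\times\epsilon_{n+1}(c+J_{n+1})&&(n\ge n_0),\\
\cA_n^0&\to C_n\times\epsilon_n(c+R_{n-1})&&(n>n_0),\\
\cB_n&\to R_n\times\epsilon_n(c+R_{n-1})&&(n>n_0),\\
\cB_{n_0}&\to R_{n_0}\times I_- .
\end{aligned}
\end{equation}

\subsection{The shears}
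The point of the above choices is that all these translations are restrictions of two smooth monotone shears.

\begin{lemma}\label{shear}
For $i=0,1$ there is a $C^\infty$ function $V$ on $[-1,1]$ such that $(s,t)\mapsto(s,t+V(s))$ realizes the translations \eqref{table} at $v_i$. It satisfies $V(0)=0$, and $V'>0$ away from the plateaus and $0$. Moreover, $\|V\|_{C^1}\to0$ as $l\to\infty$.
\end{lemma}

\begin{proof}
For $n>n_0$, the required values are, up to errors $O(\epsilon_n/n)$ with constants independent of $n_0$ and $l$,
\[
V(L_n)\approx c\epsilon_{n+1}-c'\epsilon_n,\qquad V(C_n)\approx(c-c')\epsilon_n,\qquad V(R_n)\approx c\epsilon_n-c'\epsilon_{n+1}.
\]
By \eqref{ratio} and $c\ge10c'$, the first main term is at least $0.75\,c\epsilon_{n+1}$. The main term of $V(R_{n+2})$ is positive and at most $0.6\,c\epsilon_{n+1}$. The successive differences of the three main terms are $c(\epsilon_n-\epsilon_{n+1})$ and $c'(\epsilon_n-\epsilon_{n+1})$. So for large $n_0$,
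\[
0<V(R_{n+2})<V(L_n)<V(C_n)<V(R_n).
\]
Also $V(L_{n_0})=-\tau c'_{z_+}+O(\tau^2)$ and $V(R_{n_0})=\tau c_{z_-}+O(\tau^2)$. For large $l$, the first of these is negative and the second exceeds all other values. Thus the values, together with $V(0)=0$, are ordered in the same way as the plateaus.

Fix a smooth step from $0$ to $1$ on $[0,1]$, flat at both ends and with positive derivative inside. Interpolate across each gap by a rescaled copy of it. On the two outer intervals, use a step of height $\tau$ that ends at $\pm2$. A gap adjacent to a plateau of index $n>n_0+2$ has length at least $(2n)^{-5}$, and the step across it has height $O(\epsilon_n)$. So the $j$th derivative of $V$ there is $O_j(n^{5j}\epsilon_n)$. Since $\epsilon_n\le0.6^{\,n-n_0-1}\tau^2$, the function $V$ is $C^\infty$ and flat at $0$. The remaining steps have height $O(\tau)$, and their lengths are bounded below independently of $l$. Hence $\|V\|_{C^1}\to0$.
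\end{proof}

We next perturb the shear to make it strict off $\cD_i$. Let $U$ be a fixed square around the patch at $v_i$, as in Lemma \ref{insert}.

\begin{lemma}\label{sharpen}
There is a smooth function $E$ on $\overline U$ with $E_{ss}\ge0\ge E_{tt}$, both inequalities being strict exactly off $\cD_i$. It agrees with $\int_0^sV$ to infinite order on $\cD_i$, and $\|E\|_{C^2}\to0$ as $l\to\infty$.
\end{lemma}

\begin{proof}
Let $(s_0,t_0)\in\overline U\setminus\cD_i$. We can find compact intervals $I,I'$ such that $s_0$ is interior to $I$, $V'>0$ at the ends of $I$, $t_0\notin I'$, and
\[
\cD_i\cap(I\times\R)\subset I\times I'.
\]
Indeed, there is one rectangle over each plateau, and the rectangles shrink to the origin as $s\to0$. Take $\beta\ge0$ supported in $I$, with $\beta(s_0)>0$, $\beta''(s_0)<0$, and $\beta''\le0$ outside a compact subset of $\{V'>0\}$. Take $\phi$ vanishing on $I'$, with $\phi''>0$ off $I'$. The product $\beta(s)\phi(t)$ vanishes to infinite order on $\cD_i$.

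Countably many such pairs $(\beta_j,\phi_j)$, $j\ge1$, suffice for the open sets $\{\beta_j>0,\ \beta_j''<0,\ \phi_j>0\}$ to cover $\overline U\setminus\cD_i$. Put
\[
E(s,t)=\int_0^sV-\sum_j\kappa_j\beta_j(s)\phi_j(t).
\]
Choose $\kappa_j>0$ so small that the series converges in $C^\infty(\overline U)$, its sum has $C^2$ norm at most $\tau$, and $\kappa_j\beta_j''\phi_j\le2^{-j}V'$ on $\overline U$. Then
\[
E_{ss}=\sum_j\big(2^{-j}V'-\kappa_j\beta_j''\phi_j\big),\qquad -E_{tt}=\sum_j\kappa_j\beta_j\phi_j''.
\]
All terms are non-negative, and at each point off $\cD_i$ both sums have a positive term.
\end{proof}

Let $\Theta_i$ be the map that Lemma \ref{insert} associates with this $E$. It realizes \eqref{table}. The only non-strict points of $f_2\circ\Theta_i$ in $O_i$ are those of $\cD_i$.

\subsection{The map}
By \eqref{pass} with $\epsilon=\tau$, an iterate of $f_2$ takes $R_{n_0}\times I_-$ onto
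\[
\Sigma_-=[-d/2,d/2]\times\tau(c'_{v_0}+R_{n_0})\quad\text{at }z_- .
\]
Similarly, $\cA_{n_0}$ is the image of
\[
\Sigma_+=[-d/2,d/2]\times\tau(c_{v_0}+L_{n_0})\quad\text{at }z_+ .
\]
Both $\Sigma_\pm$ are squares of side $d$, and they converge to $z_\pm$ as $l\to\infty$. We obtain $f$ from $f_2$ by four changes.
\begin{enumerate}
\item Compose on the right with $\Theta_0$ and $\Theta_1$.
\item On $\delta B$, replace $M$ by $z\mapsto\delta G(z/\delta)$, with $G$ from Proposition \ref{slow}.
\item For $k_0<|k|<l$, make $\delta S_k$ a patch with identity linear part. It is then translated onto $\delta S_{k+1}$.
\item Shift the patches at $z_\pm$ so that $f(\Sigma_-)=\delta S_{1-l}$ and $f(\delta S_l)=f_2(\Sigma_+)$.
\end{enumerate}
These changes are possible for large $l$. Indeed, the points $\delta w_k$, $|k|<l$, lie within $o(1)$ of the omitted tails of $\gamma_\pm$, so they lie where $f_2=M$. The shifts in (4) have size $o(1)$.

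The map $f$ is monotone and homotopic to $A$. It preserves the area form $\omega$ with density $\rho(z/\delta)$ near $0$ and density $1$ elsewhere. It converges to $f_2$ in $C^0$ as $l\to\infty$, uniformly in $Q$. The set $Z(f)$ is contained in the union of
\begin{itemize}
\item the saddle patches and $\delta Z(G)$;
\item the connection patches, of which two are slightly shifted, and those at $v_0,v_1$ are reduced to $\cD_0,\cD_1$;
\item the squares $\delta S_k$ with $k_0<|k|<l$.
\end{itemize}

Combining \eqref{pass} and \eqref{table}, we see that suitable iterates of $f$ act as follows:
\begin{equation}\label{rules}
\begin{aligned}
\cA_n^1&\to\cA_{n+1}&&(n\ge n_0),\\
\cA_n^0&\to\text{the part of $\cB_{n-1}$ corresponding to }C_n\subset J_n'&&(n>n_0),\\
\cB_n&\to\text{the part of $\cB_{n-1}$ corresponding to }R_n\subset J_n'&&(n>n_0),\\
\cB_{n_0}&\to\cA_{n_0}.
\end{aligned}
\end{equation}
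Each of these maps is onto and affine, with positive diagonal linear part in the coordinates $(x,y)$. The first three exchange the roles of $s$ and $t$. The last one passes through all the squares $\delta S_k$, $k_0<|k|<l$, and is a translation.

\subsection{The odometer}
Rescale the sides of each rectangle to $[0,1]$, preserving orientation. For $n>n_0$, denote the rescaled $(s,t)$ on $\cA_n$, and the rescaled $(t,s)$ on $\cB_{n-1}$, by $(\xi_n,\xi_{n+1})$. On $\cA_{n_0}$ use the same convention as on $\cB_{n_0}$. Define the digit $\omega_n$ to be $1$ if $\xi_n\in[0,r_n]$ and $0$ if $\xi_n\in[1-r_n,1]$. In either case, let $\xi_{n+2}$ be the rescaled coordinate in that subinterval. Otherwise $\omega_n$ is undefined. Repeating this, we assign to a point of $\cA_{n_0}$ successive digits $\omega_{n_0+1},\omega_{n_0+2},\dots$, up to the first undefined one.

In these terms, \eqref{rules} reads as follows. A point of $\cA_{n_0}$ goes to $\cA_{n_0+1}$ with the same coordinates. A point of $\cA_n$ with $\omega_n=1$ goes to $\cA_{n+1}$. A point of $\cA_n$ with $\omega_n=0$ goes to $\cB_{n-1}$ and acquires the digit $\omega_n=1$. A point of $\cB_n$ goes to $\cB_{n-1}$ and acquires the digit $\omega_n=0$. Each of the last three moves preserves $(\xi_{n+1},\xi_{n+2})$.

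Therefore the return map to $\cA_{n_0}$ replaces an initial block of digits $1^j0$ by $0^j1$ and preserves the remaining coordinates. It is a translation on the rectangle determined by this block.

Let $\cC\subset\cA_{n_0}$ be the set where all digits are defined. It is a product of two Cantor sets, and its area is
\begin{equation}\label{area}
d^2\prod_{n>n_0}2r_n=\frac{n_0}{n_0+1}\,d^2 .
\end{equation}
The digits identify normalized area on $\cC$ with the uniform product measure on $\{0,1\}^{\mathbb N}$. Except at the point $111\dots$, the return map on $\cC$ is the dyadic odometer.

\begin{proposition}\label{neutral}
The set $N(f)$ is contained in the union of $\bigcup_{k\in\Z}f^k\cC$ and the orbits of $p,q,0,v_0,v_1$.
\end{proposition}

\begin{proof}
Consider an orbit contained in $Z(f)$. If it stays in the saddle patches and $\delta Z(G)$, it is the orbit of $p$, $q$ or $0$, by $\mathsection 4.1$ and Proposition \ref{slow}(3).

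Otherwise it meets a connection patch or a square $\delta S_k$ with $k_0<|k|<l$. For large $l$, the only non-strict points in $O_-$ and $O_+$ are those of $\delta S_{1-l}$ and $\delta S_{l-1}$. So by ($\ast$), the orbit meets $\cD_0\cup\cD_1$ or one of these squares. The squares $\delta S_k$ and the rectangles $\cB_n$ are mapped into $\cA_{n_0}$ by forward iterates, and the rectangles $\cA_n$ by backward iterates. Hence, unless it is the orbit of $v_0$ or $v_1$, the orbit contains a point $z\in\cA_{n_0}$.

Suppose that $z\notin\cC$, and let $\omega_n$ be its first undefined digit. The return map acts on the preceding digits by adding one, and it preserves $\xi_n$ until they are all equal to $1$. This happens after finitely many returns. The orbit then descends to $\cA_n$ and lands between $\cA_n^1$ and $\cA_n^0$. There $f$ is strict, which is a contradiction.
\end{proof}

\section{Main Theorem}

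\subsection{Verification of Theorem \ref{main}}
By Proposition \ref{neutral}, the compact set $N(f)$ is a countable union of compact zero-dimensional sets. So it is zero-dimensional and contains no segment. By Proposition \ref{conj}, $f$ is topologically conjugate to $A$.

For almost every point of $\cC$, the return map has derivative equal to the identity at each of infinitely many returns. So $\chi^+=0$ almost everywhere on $\bigcup_kf^k\cC$. By Propositions \ref{hyp} and \ref{neutral}, this set coincides with $N(f)$ up to a null set. Let $K$ be the support of the restriction of $\omega$ to $N(f)$. It is compact, invariant and zero-dimensional, and has no isolated points. So $K$ is a Cantor set, and it differs from $N(f)$ by a null set. Area on $K$ is a tower over the odometer and is therefore ergodic. Area on the complement is hyperbolic and Bernoulli by Proposition \ref{hyp}.

We now estimate the area of $K$. The passage from $\cB_{n_0}$ to $\cA_{n_0}$ contains $2Q$ pairwise disjoint preimages of $\cA_{n_0}$, by Proposition \ref{slow}(2). Each contains an iterate of $\cC$. Let $a_0$ be the $dx\,dy$-area of the torus. From \eqref{area} and Proposition \ref{slow}(4),
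\[
\frac{\omega(K)}{\omega(\T)}\ \ge\ \frac{2Q(1-2\eta)^2\delta^2}{a_0+2Q(1+2\eta)\delta^2}\cdot\frac{n_0}{n_0+1}.
\]
This exceeds $1-\varepsilon$ if $\eta$ is small, $n_0$ is large, and $Q$ is large once $l$ has been fixed. The ratio is less than $1$ because $K$ is closed and is not the whole torus.

Next we approximate $f$ by Anosov maps. The set $Z(f)$ lies in finitely many disjoint small compact sets, one of which is $\delta Z(G)$. Choose a smooth function on $\T$ equal to $(y^2-x^2)/2$ near each of them, in local affine coordinates. Near $\delta Z(G)$, center these coordinates at $0$. Let $\varphi_u$ be its Hamiltonian flow with respect to $\omega$. If $\varrho$ denotes the density of $\omega$, the vector field near $Z(f)$ is $(y/\varrho,x/\varrho)$. By Proposition \ref{slow}(4), the off-diagonal entries of its derivative are positive. Hence, for small $u>0$, the map $\varphi_u$ has positive derivative on a fixed neighborhood of $Z(f)$, and $f\circ\varphi_u$ is strict there. Outside that neighborhood it is strict by continuity. Thus $f\circ\varphi_u$ preserves area and maps the positive cone strictly into itself at every point, so it is Anosov.

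Finally, by Moser's theorem \cite{Mos}, a $C^\infty$ diffeomorphism of $\T$ takes $\omega$ to a multiple of the standard area form. Conjugating by it proves Theorem \ref{main}. \qed

\subsection{Verification of Theorem \ref{genus}}
Let $g\ge2$. In $\mathsection 4.1$, choose one more periodic orbit, with at least $2g-2$ points. At each of its points, insert the second model of Lemma \ref{model} in place of a patch, with $j=0$. This adds one periodic orbit to $Z(f_1)$, $Z(f)$ and $N(f)$. It is disjoint from the closure of the connections, and the rest of the construction is unchanged. Some iterate of $f$ now fixes a set $\Delta$ of $2g-2$ points and is infinitely tangent to the identity at each of them.

Let $\pi:\Sigma\to\T$ be a double cover branched over $\Delta$. The surface $\Sigma$ has genus $g$. There are finitely many such covers, so a further iterate $f^k$ lifts to a homeomorphism $\tilde f$ of $\Sigma$. The conjugacy with $A$ also lifts. It conjugates $\tilde f$ to a lift of $A^k$, which is pseudo-Anosov. So $\tilde f$ is expansive.

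Take area-preserving charts centered at the points of $\Delta$. Give $\Sigma$ the smooth structure in which $\pi$ is $(r,\theta)\mapsto(r,2\theta)$ in polar coordinates over these charts. The lifted area form is then smooth and non-degenerate. In complex notation, $f^k(z)=z(1+u(z))$ with $u$ flat at $0$, and
\[
\tilde f(w)=\pm w\,|1+u(\pi w)|\,e^{i\arg(1+u(\pi w))/2}.
\]
The derivatives of $\pi$ grow at most polynomially in $1/|w|$, so $u\circ\pi$ is smooth and flat. Hence $\tilde f$ is a $C^\infty$ area-preserving diffeomorphism. The Cantor set $\pi^{-1}K$ has the same normalized area as $K$. Its exponents vanish almost everywhere, by recurrence to a compact set away from the branch points. \qed

\section{Equilibrium states and entropy}

\subsection{Proof of Corollary \ref{thermo}}
Ruelle's inequality \cite{Rue} gives $h_\mu(f)\le\int\chi^+d\mu$ for every invariant $\mu$. Hence $\mathscr P(t)\le0$ for $t\ge1$. The measure $m_K$ has zero entropy and zero exponents, so it attains the value $0$.

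Let $\chi>0$ be the exponent of $m_{\T\setminus K}$. By Pesin's formula \cite{Pes}, this measure has entropy $\chi$. It is therefore a second ergodic equilibrium state at $t=1$, and $\mathscr P(t)\ge(1-t)\chi>0$ for $t<1$. The last assertion is part of Theorem \ref{main}(2). \qed

\subsection{Proof of Proposition \ref{sharp}}
If $F$ is a lift of $f$, then $F-A$ is periodic. So the mean of $Df$ with respect to $dx\,dy$ is the positive matrix $A$. The two off-diagonal entries of $Df$ are therefore positive on non-empty open sets $U_1$ and $U_2$. By topological mixing, $U_1\cap f^{-n}U_2\neq\emptyset$ for some $n\ge1$, and $f^{n+1}$ is strict on this open set. Proposition \ref{hyp} gives $\chi^+>0$ almost everywhere on it, and Pesin's formula gives positive entropy.

If $f$ is real-analytic, neither off-diagonal entry vanishes on a set of positive area. So $N(f)$ is a null set, and $f$ is Bernoulli by Proposition \ref{hyp}. \qed

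\end{document}
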